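\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Gg}[1]{G\langle #1\rangle}

\begin{document}

\title{Optimal Strong Connectivity Preservers\\ via Guarded Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every simple directed graph on $n$ vertices has a \emph{$k$-connectivity preserver} with $O(kn)$ edges, that is, a subgraph with the same strongly $i$-edge-connected components for all $i\le k$. The bound is optimal for every $k<n$, and it matches the classical sparse certificates of Nagamochi and Ibaraki for undirected graphs. The best earlier bounds were $O(k4^kn\log n)$ and $O(n\sqrt{kn})$~\cite{HSW25}. We also obtain $O(kn\log(2k))$ edges for multigraphs, and $O(k^3n)$ edges for vertex connectivity.

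These results follow from a structural theorem: in any simple directed graph, only $O(kn)$ edges have the property that their failure breaks one of these components. The proof combines a new balanced decomposition of arbitrary directed graphs with a rank argument that counts the edges between its parts.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

A \emph{$k$-connectivity preserver} is a subgraph that retains the strong connectivity of every pair of vertices up to the value $k$. Formally, let $\lambda_G(u,v)$ be the maximum number of edge-disjoint paths from $u$ to $v$ in a directed graph $G$, and let $\kappa_G(u,v)=\min\{\lambda_G(u,v),\lambda_G(v,u)\}$. A spanning subgraph $H$ is a $k$-connectivity preserver if
\[
\min\{\kappa_H(u,v),k\}=\min\{\kappa_G(u,v),k\}\qquad\text{for all }u\ne v.
\]
Equivalently, $G$ and $H$ have the same strongly $i$-edge-connected components for each $i\le k$. We want $H$ to have as few edges as possible.

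For undirected graphs, the answer is $\Theta(kn)$~\cite{NI92}. For directed graphs, this bound is known in special cases. If $G$ itself is $k$-edge-connected, then $2k(n-1)$ edges suffice~\cite{Dal77}, and if $k\le2$, then $O(n)$ edges suffice~\cite{GILP16,GIKPP17}.

The general bounds are much weaker. Chakraborty and Choudhary~\cite{CC20} gave a subquadratic bound for every constant $k$. Hoppenworth, Saranurak, and Wang~\cite{HSW25} improved it to $O(k4^kn\log n)$, and gave a second construction with $O(n\sqrt{kn})$ edges. So one had to lose either a factor exponential in $k$ or a factor polynomial in $n$, and the natural question was open:
\begin{center}
\emph{Can strong connectivity be preserved as sparsely as undirected connectivity?}
\end{center}

We show that it can, for all values of $k$.

\begin{theorem}\label{thm:main}
For every $k\ge1$, every simple directed graph on $n$ vertices has a $k$-connectivity preserver with $O(kn)$ edges. If parallel edges are allowed, then $O(kn\log(2k))$ edges suffice. The preserver can be found in deterministic polynomial time.
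\end{theorem}

For $k<n$, every preserver of the complete directed graph has minimum in-degree at least $k$, so the first bound is tight up to a constant factor. To our knowledge, a bound linear in $n$ was not known for any fixed $k\ge3$. Theorem~\ref{thm:vertex} gives a linear bound for vertex connectivity as well.

\paragraph{Many components are harder than one.}
By a theorem of Lov\'asz~\cite{Lov73}, the connectivities from one root to all vertices can be preserved up to $k$ with $k$ edges entering each vertex. Applying this in both directions preserves any \emph{one} component with $2kn$ edges. However, the paths that hold a component together may run through the whole graph, and there may be $\Omega(n)$ components. Any solution must also use the symmetry of $\kappa$: a complete bipartite graph directed from one side to the other shows that preserving all the values $\lambda(u,v)$ takes $\Omega(n^2)$ edges, already for $k=1$.

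\paragraph{Our main technical contribution: counting critical edges.}
Call an edge $e$ of $G$ \emph{$k$-critical} if $G-e$ is not a $k$-connectivity preserver of $G$. The $1$-critical edges are the strong bridges, of which there are at most $2n-2$~\cite{ILS12}. We extend this fact to all $k$.

\begin{theorem}\label{thm:critical}
Let $1\le r\le k$, and let $G$ be a directed graph in which at most $r$ of the $k$-critical edges share any given tail and head. For every $W\subseteq V(G)$, the number of $k$-critical edges with both ends in $W$ is $O(k|W|\log(2r))$.
\end{theorem}

All edges of a minimal preserver are critical in it, so Theorem~\ref{thm:main} follows. The bound holds on every vertex subset, so the critical edges of a simple graph have arboricity $O(k)$. Storing them in a hash table gives an oracle of size $O(kn)$ that tells in constant time whether the failure of a given edge changes any strongly $i$-edge-connected component with $i\le k$.

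\paragraph{Roadmap.}
Section~\ref{sec:overview} explains the proof informally, and Section~\ref{sec:prelim} sets up the basic facts about critical edges. Section~\ref{sec:decomp} proves the decomposition theorem. Section~\ref{sec:preserver} applies it recursively to prove Theorems~\ref{thm:main} and~\ref{thm:critical}, and then treats vertex connectivity.

\paragraph{Fault tolerance.}
The starting point of this work is the fault-tolerant strong connectivity oracle of Anand, Saranurak, and Wang~\cite{ASW26}, which brings directed graphs close to undirected graphs when the number of failures is constant. When $k$ arbitrary edges may fail, an exponential dependence on $k$ cannot be avoided~\cite{BCR18,HSW25}. The bound $O(k4^kn\log n)$ above comes from a reduction to that setting and inherits its exponential factor. We do not improve the oracle of~\cite{ASW26}. We show that for the connectivity values themselves, the gap between simple directed and undirected graphs disappears for all $k$.

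\paragraph{More related work.}
Several ingredients of the proof have precedents. We follow~\cite{ASW26} in covering small cuts by inclusion-maximal sets and controlling the overlaps of these sets through their boundaries. Charging an edge to the small side of its cut appears in~\cite{HSW25}. Guards, and the method of keeping them small by splitting them, come from directed tree decompositions~\cite{JRST01}. Paying $O(k^2)$ for each of $O(n/k)$ separations is in the spirit of Mader's theorem on highly connected subgraphs~\cite{Mad72}. Our rank argument is a variant of the tensor method of Lov\'asz~\cite{Lov77}. That method was applied to cuts by Kratsch and Wahlstr\"om~\cite{KW20}, in an ordered form by He, Li, and Wahlstr\"om~\cite{HLW21}, and with truncated ranks by Liu~\cite{Liu23}.

\section{Technical Overview}\label{sec:overview}

Each critical edge $e$ enters a set $Y_e$ that is a minimum cut of some component $C_e$ and has at most $k$ entering edges. We call the vertices of $C_e$ outside $Y_e$ the \emph{sources} of $e$, and those inside its \emph{sinks}.

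\paragraph{Strong Connectivity Preserver}
Our decomposition splits the vertices into balanced parts. Each part has a \emph{guard} of size $O(k)$, which blocks all walks that leave the part and come back. Each critical edge between parts is assigned to one of its ends, and a vertex receives $O(k)$ edges. Recursing on the parts already gives the bound $O(kn\log n)$.

To remove the logarithm, we use a second property of the assigned edges, which we call \emph{lightness}. If a set $D$ has $O(k)$ outgoing edges, then only $O(k^2)$ edges of a light set enter $D$ and have a sink outside $D$, however large $D$ is.

Take an edge $e$ assigned to its head, and follow the head down the recursion. There is a closed walk from $C_e$ through $e$ back to $C_e$, and each guard that we meet must block it. Roughly, a guard blocks either the way from the source to $e$, or the way from $e$ to the sink. The edges of the first kind again form a light set. If $e$ is of the first kind all the way down, then its head pays for it at the bottom. Otherwise $e$ changes kind at some node, and by lightness only $O(k^2)$ edges do so there. In a simple graph we can stop the recursion at parts with $k$ vertices, so there are $O(n/k)$ internal nodes and the total is $O(kn)$.

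\paragraph{Guarded Decomposition}
If there is a suitable balanced cut with at most $k$ edges, we use it. Otherwise every $Y_e$ is small or has a small complement. Consider the small ones. By submodularity, a set that contains a sink of $e$ can absorb $Y_e$ without increasing its number of entering edges. Absorbing repeatedly gives \emph{clusters}, and these stay small because there is no balanced cut.

Clusters may overlap heavily. However, the regions that belong to a single cluster are disjoint, so one of them touches only $O(k)$ boundary edges of clusters. We remove that cluster and repeat. This orders the clusters, and each vertex joins the last cluster that contains it. The $O(k)$ boundary edges seen by a cluster when it is removed form its guard.

\paragraph{Proving Lightness}
A critical edge is indispensable in two ways. The flow from its source cannot replace it by edges with heads in $Y_e$, and the flow to its sink cannot replace it by edges with heads outside $Y_e$. We express these two facts by two vectors of dimension $O(k)$. Their tensor products, over all the edges being counted, are linearly independent, which gives the bound $O(k^2)$.

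\section{Preliminaries}\label{sec:prelim}

\paragraph{Graph Notions.}
Throughout, $G=(V,E)$ is a directed graph without loops, and $k\ge1$ is fixed. The graph is \emph{simple} if no two edges have the same tail and the same head. For $X\subseteq V$, the edges entering and leaving $X$ are $\delta^-(X)$ and $\delta^+(X)$, and $\rho(X)=|\delta^-(X)|$. A subscript names the graph when it is not $G$. Let $d(X,Y)$ be the number of edges between $X\setminus Y$ and $Y\setminus X$, in either direction. Then
\begin{equation}\label{eq:submod}
\rho(X)+\rho(Y)=\rho(X\cap Y)+\rho(X\cup Y)+d(X,Y).
\end{equation}
By Menger's theorem, $\lambda(u,v)$ is the minimum of $\rho(X)$ over the sets $X$ with $u\notin X$ and $v\in X$. With the convention $\lambda(u,u)=\infty$, this gives $\lambda(u,w)\ge\min\{\lambda(u,v),\lambda(v,w)\}$.

\paragraph{Classes.}
For every $j\ge1$, the relation $\kappa(u,v)\ge j$ is an equivalence relation. By a \emph{class} we mean an equivalence class of one of these relations that has at least two vertices. The classes containing a given vertex form a chain under inclusion. Let $\kappa(C)$ be the minimum of $\lambda(u,v)$ over $u,v\in C$. Then $C$ is an equivalence class of the relation with $j=\kappa(C)$. A set $X$ \emph{splits} $C$ if $C\cap X$ and $C\setminus X$ are both nonempty, and in this case $\rho(X)\ge\kappa(C)$.

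\paragraph{Critical Edges.}
We shorten $k$-critical to \emph{critical}. If $e$ is critical, then there are $u,v$ with $j=\kappa(u,v)\le k$ and $\lambda_{G-e}(u,v)=j-1$. By Menger's theorem we can therefore fix a class $C_e$ and a set $Y_e$ such that
\[
e\text{ enters }Y_e,\qquad Y_e\text{ splits }C_e,\qquad \rho(Y_e)=\kappa(C_e)\le k.
\]
The \emph{sources} of $e$ are the vertices of $C_e\setminus Y_e$, and its \emph{sinks} are the vertices of $C_e\cap Y_e$.

Reversing all edges and complementing every $Y_e$ keeps the classes and the critical edges. It exchanges heads with tails, and sources with sinks. We call this operation \emph{reversal}. Each statement below also holds in its reversed form.

\begin{lemma}\label{lem:uncross}
Let $e$ be critical and let $X\subseteq V$.
\begin{enumerate}
\item If some source of $e$ is outside $X$, then $\rho(X\cup Y_e)\ge\rho(Y_e)$ and $\rho(X\cap Y_e)\le\rho(X)$.
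\item If some sink of $e$ is in $X$, then $\rho(X\cup Y_e)+d(X,Y_e)\le\rho(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $X\cup Y_e$ splits $C_e$, and in the second case $X\cap Y_e$ does. That set has at least $\kappa(C_e)=\rho(Y_e)$ entering edges. Now apply~\eqref{eq:submod}.
\end{proof}

The next lemma is where the symmetry of $\kappa$ is essential.

\begin{lemma}\label{lem:chain}
If $e$ is critical and $Y_e$ splits a class $C$, then $C_e\subseteq C$.
\end{lemma}

\begin{proof}
Let $j=\kappa(C)$, so that $j\le\rho(Y_e)=\kappa(C_e)$. Pick $a\in C\setminus Y_e$ and $b\in C\cap Y_e$, and a source $u$ and a sink $v$ of $e$. If $v\in X$ and $a\notin X$, then $\rho(X)\ge\rho(X\cup Y_e)\ge\lambda(a,b)\ge j$ by Lemma~\ref{lem:uncross}. Hence $\lambda(a,v)\ge j$. If $b\in X$ and $u\notin X$, then $\rho(X)\ge\rho(X\cap Y_e)\ge\lambda(a,b)\ge j$. Hence $\lambda(u,b)\ge j$. Since also $\lambda(v,u)\ge j$ and $\lambda(b,a)\ge j$, we get $\kappa(a,u)\ge j$. So $u\in C$, and $\kappa(C_e)\ge j$ gives $C_e\subseteq C$.
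\end{proof}

\paragraph{Linkages.}
For edge sets $R,S$ of a graph $H$, an \emph{$R$--$S$ walk} is a walk whose first edge is in $R$ and whose last edge is in $S$. These two edges may coincide. Let $\nu_H(R,S)$ be the maximum number of edge-disjoint $R$--$S$ walks. By Menger's theorem, it is also the minimum size of an edge set that meets all such walks. We use a standard linear representation of these numbers; see~\cite{Mas72,CLL13}.

\begin{lemma}\label{lem:matrix}
For every loopless directed graph $H$ there is a real matrix $\Lambda$, with rows and columns indexed by $E(H)$, such that the submatrix $\Lambda[R,S]$ has rank $\nu_H(R,S)$ for all $R,S\subseteq E(H)$.
\end{lemma}

\begin{proof}
Let $\Xi$ be a matrix whose entry $(f,g)$ is nonzero exactly when the head of $f$ is the tail of $g$, with algebraically independent nonzero entries. Put $\Lambda=(I-\Xi)^{-1}$. It suffices to show, for $|R|=|S|$, that $\Lambda[R,S]$ is nonsingular exactly when $\nu_H(R,S)=|R|$.

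By Jacobi's identity, $\Lambda[R,S]$ is nonsingular exactly when $(I-\Xi)[E(H)\setminus S,E(H)\setminus R]$ is. The nonzero terms of the latter determinant are distinct monomials. They correspond to the bijections from $E(H)\setminus S$ to $E(H)\setminus R$ that send each edge to itself or to an edge leaving its head. Iterating such a bijection from the edges of $R$ gives $|R|$ edge-disjoint $R$--$S$ walks. Conversely, such walks, shortened so that no edge repeats, define such a bijection.
\end{proof}

\section{Guarded Decomposition}\label{sec:decomp}

We need two definitions to state the decomposition. For $T\subseteq E$ and $A\subseteq V$, let $\Gg{T,A}$ be obtained from $G-T$ by adding \emph{class arcs}: for each class disjoint from $A$, we add an arc from each of its vertices to each other one.

\begin{definition}
A pair $(T,A)$ is a \emph{guard} of $Z\subseteq V$ if every walk of $\Gg{T,A}$ that starts and ends in $Z$ stays in $Z$. The \emph{size} of the guard is $|T|+k|A|$.
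\end{definition}

\begin{definition}
A set $F$ of critical edges is \emph{$c$-head-light} if the following hold.
\begin{enumerate}
\item[(L1)] Every vertex is the head of at most $ck$ edges of $F$.
\item[(L2)] For every $D\subseteq V$, writing $\ell=|\delta^+(D)|$, at most $c(k+\ell)\ell$ edges of $F$ enter $D$ and have a sink outside $D$.
\end{enumerate}
It is \emph{$c$-tail-light} if it is $c$-head-light after reversal.
\end{definition}

Lightness passes to subsets, and the constants add up under unions.

\begin{theorem}\label{thm:decomp}
For every probability distribution $\omega$ on $V$, there is a family of disjoint vertex sets, called parts, with the following properties.
\begin{enumerate}
\item Every part $Z$ satisfies $\omega(Z)\le2/3$ and has a guard of size at most $5k$.
\item Each critical edge that does not have both ends in one part is assigned to one of its ends, and that end lies in a part. For every part $Z$, the edges assigned to a head in $Z$ form a $42$-head-light set, and the edges assigned to a tail in $Z$ form a $42$-tail-light set.
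\end{enumerate}
\end{theorem}

We first give a criterion for lightness. We then construct the parts, and finally check the criterion for the edges between them.

\subsection{Light Edge Sets}

The following two lemmas say that a critical edge is indispensable on the side of its sources and on the side of its sinks.

\begin{lemma}\label{lem:left}
Let $e$ be critical with a source $u$, and let $H$ be obtained from $G$ by deleting some edges whose tails are in $Y_e$. Let $D\subseteq V$, and let $S\ni e$ be a set of edges of $H$ that enter $D$ and have their heads in $Y_e$. Then $\nu_H(R,S-e)<\nu_H(R,S)$ for $R=\delta_H^+(u)\cup\delta_H^+(D)$.
\end{lemma}

\begin{proof}
For $N\subseteq V\setminus(D\cup\{u\})$ and $F\subseteq S$, consider the disjoint union
\[
Q(N,F)=\delta^-_H(N)\cup\{f\in F:\text{the tail of $f$ is outside }N\}.
\]
Every $R$--$F$ walk starts outside $N$, so it meets $Q(N,F)$.

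Let $Q$ be a minimum edge set meeting all $R$--$S$ walks. Let $N$ be the set of starting vertices of those walks in $H-Q$ that end with an edge of $S$ and visit $D$ only in their last vertex. Then $N$ avoids $D$ and $u$. Moreover, $Q(N,S)\subseteq Q$. Indeed, an edge of $S\setminus Q$ has its tail in $N$. If an edge outside $Q$ has its head in $N$, then its tail is not in $D$, since otherwise it would begin an $R$--$S$ walk avoiding $Q$. So its tail is in $N$.

Let $N'=N\cap Y_e$. The deleted edges enter neither $Y_e$ nor $N\cup Y_e$, so Lemma~\ref{lem:uncross} gives $\rho_H(N\cup Y_e)\ge\rho_H(Y_e)$. By~\eqref{eq:submod} in $H$,
\[
\rho_H(N')+d_H(N,Y_e)\le\rho_H(N).
\]
Each edge of $S$ with tail in $N\setminus N'$ has its head in $Y_e\setminus N$, so it is counted by $d_H(N,Y_e)$. Therefore $|Q(N',S)|\le|Q(N,S)|\le|Q|$. The tail of $e$ is outside $N'$, and so $|Q(N',S-e)|\le|Q|-1$.
\end{proof}

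\begin{lemma}\label{lem:right}
Let $e$ be a critical edge that enters $D$ and has a sink outside $D$. Let $S$ be a set of edges that enter $D$ and have their heads outside $Y_e$. Then $\nu_G(S,\delta^+(D))<\nu_G(S+e,\delta^+(D))$.
\end{lemma}

\begin{proof}
For $N\subseteq D$ and $F\subseteq S+e$, the disjoint union
\[
Q(N,F)=\delta^+(N)\cup\{f\in F:\text{the head of $f$ is outside }N\}
\]
meets every $F$--$\delta^+(D)$ walk. Let $Q$ be a minimum edge set meeting all $(S+e)$--$\delta^+(D)$ walks. Let $N$ be the set of last vertices of those walks in $G-Q$ that begin with an edge of $S+e$ and then stay in $D$. As in the previous proof, $Q(N,S+e)\subseteq Q$.

The set $X=V\setminus N$ contains a sink of $e$, so Lemma~\ref{lem:uncross} gives
\[
|\delta^+(N\setminus Y_e)|+d(X,Y_e)\le|\delta^+(N)|.
\]
An edge of $S$ has its head in $N\setminus Y_e$ exactly when it has its head in $N$. Hence $|Q(N\setminus Y_e,S)|\le|Q(N,S)|-d(X,Y_e)$. If the head of $e$ is in $N$, then $e$ goes from $X\setminus Y_e$ to $Y_e\setminus X$, and $d(X,Y_e)\ge1$. Otherwise $|Q(N,S)|=|Q(N,S+e)|-1$. In both cases $|Q(N\setminus Y_e,S)|\le|Q|-1$.
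\end{proof}

\begin{lemma}\label{lem:criterion}
Let $c\ge1$ be an integer, and let $e_1,\dots,e_m$ be distinct critical edges with chosen sources $u_1,\dots,u_m$. Let $S_i$ consist of the edges $e_h$ with $h\le i$ whose heads are in $Y_{e_i}$. Suppose that for every $i$ there are edge sets $R_i$ and $T_i$, with $|T_i|\le ck$, such that
\begin{enumerate}
\item[(a)] $R_i$ meets every walk that starts at $u_i$ and ends with an edge of $S_i$;
\item[(b)] $T_i$ meets every $(R_1\cup\dots\cup R_i)$--$S_i$ walk.
\end{enumerate}
Then $\{e_1,\dots,e_m\}$ is $c$-head-light.
\end{lemma}

\begin{proof}
The hypothesis passes to subsequences. So for (L1) we may assume that all the edges have the same head $w$, and we put $D=\{w\}$ and $H=G-\delta^+(w)$. For (L2) we may assume that all the edges enter the given set $D$ and have a sink outside it, and we put $H=G$. In either case, let $\Lambda$ be the matrix of Lemma~\ref{lem:matrix} for $H$, and let
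\[
\bar R_i=\big((R_1\cup\dots\cup R_i)\cap E(H)\big)\cup\delta_H^+(D).
\]
By (b), the rank of $\Lambda[\bar R_i,S_i]$ is at most $ck+|\delta^+_H(D)|$. We claim that
\begin{equation}\label{eq:coloop}
\text{column $e_i$ of $\Lambda[\bar R_i,S_i]$ is not in the span of its other columns.}
\end{equation}
By Lemma~\ref{lem:left}, this is true with the row set $\delta^+_H(u_i)\cup\delta^+_H(D)$ in place of $\bar R_i$. Hence it is true with the larger row set $R'=\bar R_i\cup\delta_H^+(u_i)$. By (a), every $R'$--$S_i$ walk in $H$ has a suffix that is an $\bar R_i$--$S_i$ walk. Thus
\[
\nu_H(\bar R_i,S_i)=\nu_H(R',S_i)>\nu_H(R',S_i-e_i)\ge\nu_H(\bar R_i,S_i-e_i),
\]
which proves~\eqref{eq:coloop}.

For (L1), we have $S_i=\{e_1,\dots,e_i\}$ and $\delta_H^+(D)=\emptyset$. By~\eqref{eq:coloop}, no column of $\Lambda[\bar R_m,S_m]$ is in the span of the earlier ones. So $m\le ck$.

For (L2), let $\ell=|\delta^+(D)|$ and $K=ck+\ell$. Let $\alpha^i_h$ be the column $\Lambda[\bar R_i,e_h]$, and let $\beta_h\in\mathbb R^\ell$ be the row $\Lambda[e_h,\delta^+(D)]$. We show by induction on $i$ that there is a linear map $L:\mathbb R^{\bar R_i}\to\mathbb R^K$ for which the tensors
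\[
L\alpha^i_h\otimes\beta_h,\qquad h=1,\dots,i,
\]
are linearly independent. For $i=m$ this gives $m\le K\ell\le c(k+\ell)\ell$, as required.

Some $L$ makes the first $i-1$ tensors independent. For $i=1$ this is vacuous, and for $i>1$ we extend the previous map by zero on the new coordinates. Some $L$ is injective on the span of $\{\alpha^i_h:e_h\in S_i\}$, because this span has dimension at most $K$. Each of these two properties holds outside the zero set of a nonzero polynomial in the entries of $L$, so we can choose $L$ with both.

By~\eqref{eq:coloop} and injectivity, there is a linear functional $\phi$ with $\phi(L\alpha^i_i)=1$ and $\phi(L\alpha^i_h)=0$ for all $e_h\in S_i-e_i$. By Lemma~\ref{lem:right}, there is a linear functional $\psi$ with $\psi(\beta_i)=1$ and $\psi(\beta_h)=0$ whenever the head of $e_h$ is outside $Y_{e_i}$. Then $\phi\otimes\psi$ vanishes on the first $i-1$ tensors and not on the last one. This completes the induction.
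\end{proof}

Two special cases will be used repeatedly.

\begin{corollary}\label{cor:light}
Let $F=\{e_1,\dots,e_m\}$ be a set of critical edges with chosen sources $u_1,\dots,u_m$, and let $c\ge1$ be an integer.
\begin{enumerate}
\item If a set $T$ of at most $ck$ edges meets every walk that starts at a chosen source and ends with an edge of $F$, then $F$ is $c$-head-light. This applies in particular if $F\subseteq T$.
\item If $u_h\notin Y_{e_i}$ for all $h\le i$, then $F$ is $1$-head-light. This applies in particular if the edges have a common source.
\end{enumerate}
\end{corollary}

\begin{proof}
Use Lemma~\ref{lem:criterion} with $R_i=T_i=T$ in the first case, and with $R_i=\delta^+(u_i)$ and $T_i=\delta^-(Y_{e_i})$ in the second.
\end{proof}

\subsection{Partitions}

Call $M\subseteq V$ an \emph{in-set with root $a\in M$} if $\rho(M)\le k$ and every class split by $M$ contains $a$. \emph{Out-sets} are defined in the same way, with $|\delta^+(M)|\le k$. By Lemma~\ref{lem:chain}, $Y_e$ is an in-set rooted at any sink of $e$, and $V\setminus Y_e$ is an out-set rooted at any source.

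\begin{lemma}\label{lem:balanced}
Theorem~\ref{thm:decomp} holds if some in-set or out-set $M$ satisfies $1/3\le\omega(M)\le2/3$.
\end{lemma}

\begin{proof}
By reversal, assume that $M$ is an in-set with root $a$. Take the parts $M$ and $V\setminus M$, and let $T=\delta^-(M)$. No arc of $\Gg{T,\{a\}}$ enters $M$, so $(T,\{a\})$ is a guard of both parts.

We divide the critical edges between the parts into four sets and apply Corollary~\ref{cor:light} to each. The edges in $T$ form a $1$-head-light set. The remaining edges leave $M$. Those with a source outside $M$ form a $1$-head-light set, because a walk from such a source to an edge leaving $M$ meets $T$. Symmetrically, those with a sink in $M$ form a $1$-tail-light set. For every other edge $e$, all sources are in $M$ and no sink is. Then $M$ splits $C_e$, so $a\in C_e$, and $a$ is a source of $e$. These edges form a $1$-head-light set. Assign the third set to tails and the others to heads.
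\end{proof}

For the rest of this section, assume that no such balanced set exists. Then every critical edge $e$ is either \emph{inward}, meaning $\omega(Y_e)<1/3$, or \emph{outward}, meaning $\omega(V\setminus Y_e)<1/3$.

Call a set \emph{closed} if it contains $Y_f$ whenever it contains a sink of an inward edge $f$. Intersections of closed sets are closed, so each vertex $a$ lies in a unique smallest closed set $M(a)$. The \emph{in-clusters} are the inclusion-maximal sets among the $M(a)$, where $a$ ranges over the sinks of inward edges. For each in-cluster we fix one such vertex $a$ that generates it, and call it the root. The \emph{out-clusters} and their roots are defined from the outward edges by reversal.

\begin{lemma}\label{lem:clusters}
The in-clusters have the following properties.
\begin{enumerate}
\item Each in-cluster $M$ is an in-set with its chosen root, and $\omega(M)<1/3$.
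\item The root of an in-cluster lies in no other in-cluster.
\item A class that is contained in an in-cluster is split by no in-cluster.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ be a sink of an inward edge $e$. We obtain $M(a)$ by starting from $M=Y_e$ and repeatedly replacing $M$ by $M\cup Y_f$, where $f$ is inward and has a sink in $M$. We show that $M$ remains an in-set with root $a$ and weight less than $1/3$.

By Lemma~\ref{lem:uncross}, $\rho(M\cup Y_f)\le\rho(M)\le k$. Let $C$ be a class split by $M\cup Y_f$. If $C$ were disjoint from $M$, then $Y_f$ would split it, and Lemma~\ref{lem:chain} would give $C\supseteq C_f$. This is impossible because $C_f$ meets $M$. So $M$ splits $C$, and $a\in C$. Thus $M\cup Y_f$ is an in-set. Its weight is less than $2/3$, and hence less than $1/3$ by our assumption. This proves the first property.

If an in-cluster contains the root $a$ of an in-cluster $M(a)$, then it contains $M(a)$ because it is closed, and so the two are equal. For the third property, suppose that $C\subseteq M$ and that $M'$ splits $C$. Then $M'\ne M$, and the root of $M'$ lies in $C\subseteq M$, contradicting the second property.
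\end{proof}

We now put all clusters in one order. An in-cluster and an out-cluster count as different even if they are equal as sets. The \emph{boundary} of an in-cluster $M$ is $\delta^-(M)$, and that of an out-cluster $M$ is $\delta^+(M)$.

Given an order $M_1,M_2,\dots$, let $P_s$ be the set of vertices of $M_s$ that lie in no later cluster of the same kind. Let $A_s$ be the set of those roots of $M_s,M_{s+1},\dots$ that lie in $P_s$. Let $B_s$ consist of the boundary of $M_s$, together with those boundary edges of later clusters, of either kind, that have
\begin{itemize}
\item their tail in $P_s$, if $M_s$ is an in-cluster;
\item their head in $P_s$, if $M_s$ is an out-cluster.
\end{itemize}

\begin{lemma}\label{lem:order}
There is an order in which $|B_s|+k|A_s|\le5k$ and $|A_s|\le4$ for all $s$.
\end{lemma}

\begin{proof}
Suppose that $t$ clusters remain to be numbered. They have at most $kt$ boundary edges and at most $t$ roots. Give each of these edges weight $1$ and each of these roots weight $k$. The \emph{private region} of a remaining cluster consists of its vertices that lie in no other remaining cluster of the same kind. The \emph{load} of an in-cluster is the weight of the roots in its private region, plus the weight of the edges with their tails there. For an out-cluster, use heads instead.

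Private regions of the same kind are disjoint, so the loads sum to at most $4kt$. Number next a cluster with load at most $4k$. Its own boundary adds at most $k$ edges.
\end{proof}

Fix such an order. Let $p(y)$ be the index of the last cluster containing the vertex $y$, with $p(y)=0$ if there is none. Our parts are
\[
Z_s=\{y:p(y)=s\}\subseteq P_s,\qquad s\ge1.
\]

\begin{lemma}\label{lem:monotone}
Let $M_s$ be an in-cluster, and let $(y,z)$ be an edge outside $B_s$ with $y\in P_s$ and $z\in M_s$. Then $z\in P_s$ and $p(z)\ge p(y)$.
\end{lemma}

\begin{proof}
The edge is in the boundary of no later cluster. Since $y$ lies in no later in-cluster, neither does $z$. Also, each later out-cluster that contains $y$ contains $z$.
\end{proof}

\begin{lemma}\label{lem:guard}
For every $s$, the pair $(B_s,A_s)$ is a guard of $Z_s$.
\end{lemma}

\begin{proof}
By reversal, assume that $M_s$ is an in-cluster. Its root is in $A_s$ by Lemma~\ref{lem:clusters}, so no arc of $\Gg{B_s,A_s}$ enters $M_s$. Hence a walk of this graph that ends in $Z_s$ lies in $M_s$.

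Let $C$ be a class that meets $P_s$ and avoids $A_s$. Then $C\subseteq M_s$, and so $C\subseteq P_s$ by Lemma~\ref{lem:clusters}. No later out-cluster splits $C$, since its root would belong to $C\cap A_s$. Hence $p$ is constant on $C$. Together with Lemma~\ref{lem:monotone}, this shows that a walk from $Z_s$ to $Z_s$ stays in $P_s$ and that $p$ never decreases along it. So $p$ equals $s$ on the whole walk.
\end{proof}

\subsection{Edges Between the Parts}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
By Lemma~\ref{lem:balanced}, we may assume that there is no balanced in-set or out-set, and we use the parts $Z_s$. Lemmas~\ref{lem:clusters}, \ref{lem:order} and~\ref{lem:guard} give the first property. The construction is symmetric under reversal, so for the second property we discuss only inward edges.

Let $e=(x,w)$ be an inward edge that does not have both ends in one part. Let $s=s(e)$ be the largest index of an in-cluster containing a sink of $e$. Since $M_s$ is closed,
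\[
w\in Y_e\subseteq M_s.
\]
In particular, $w$ lies in a part, and $p(x)\ne p(w)$. We give $e$ the first of the following five types that applies. Edges of Types 1--4 are assigned to their heads.

\medskip\noindent\emph{Type 1: $C_e\not\subseteq M_s$.}
We choose a source that is outside $M_s$ and lies in at most one in-cluster. Take any vertex of $C_e\setminus M_s$. If it lies in no in-cluster, choose it. Otherwise it lies in an in-cluster $M_t\ne M_s$. Since $M_s$ splits $C_e$, Lemma~\ref{lem:clusters} shows that $M_t$ does not contain $C_e$, and so $M_t$ splits it. The root of $M_t$ is therefore in $C_e$, and it lies in no other in-cluster. Choose this root.

Color each in-cluster red or blue, independently and uniformly at random. Keep $e$ if $M_s$ is red and its chosen source lies in no red cluster. No chosen source of a kept edge lies in $Y_f$ for a kept edge $f$, so the kept edges form a $1$-head-light set by Corollary~\ref{cor:light}. Each edge is kept with probability at least $1/4$. Taking expectations in (L1) for a fixed vertex, and in (L2) for a fixed $D$, shows that the edges of Type 1 form a $4$-head-light set.

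For all the remaining types, $C_e\subseteq M_s$. A later in-cluster that meets $C_e$ would contain it by Lemma~\ref{lem:clusters}, contrary to the choice of $s$. Hence $C_e\subseteq P_s$.

\medskip\noindent\emph{Type 2: $w\notin P_s$.}
Color the in-clusters as above. Keep $e$ if $M_s$ is red and the last in-cluster containing $w$ is blue. This has probability $1/4$. Order the kept edges by nondecreasing $s(e)$, and choose any sources. We apply Lemma~\ref{lem:criterion} with $R_i=\delta^+(u_i)$ and $T_i=B_{s(e_i)}$.

Condition (a) is immediate. For (b), write $s=s(e_i)$. Suppose that a walk from some $u_h$ with $h\le i$ ends with an edge of $S_i$ and avoids $B_s$. It ends in $M_s$, so it lies in $M_s$. Since $u_h\in P_{s(e_h)}$ and $s(e_h)\le s$, this forces $u_h\in P_s$. By Lemma~\ref{lem:monotone}, the walk ends in $P_s$. But the head of a kept edge cannot lie in $P_s$, because $M_s$ is red. So the kept edges form a $5$-head-light set, and the edges of Type 2 form a $20$-head-light set.

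For the remaining types, $w\in P_s$. Define the \emph{height} of $e$ to be $p(x)$ if $x\in P_s$ and $e\notin B_s$, and to be $0$ otherwise.

\medskip\noindent\emph{Type 3: for some source $u$, the value $p(u)$ exceeds the height of $e$.}
Choose such a source. Order these edges by nondecreasing $s(e)$, and break ties by nondecreasing height. For $s=s(e_i)$, let $T_i=B_s$, and let $R_i$ consist of the edges with tail in $P_s$ that belong to $B_s$ or leave $M_s$. We check the conditions of Lemma~\ref{lem:criterion}.

An edge $e_h\in S_i$ has its head in $M_s\cap P_{s(e_h)}$. So $s(e_h)=s$, and the height of $e_h$ is at most that of $e_i$. By Lemma~\ref{lem:monotone}, a walk from $u_i$ that avoids $R_i$ stays in $P_s$, avoids $B_s$, and never decreases $p$. If it ended with $e_h$, then the height of $e_h$ would be at least $p(u_i)$, which exceeds the height of $e_i$. This proves (a).

For (b), consider a walk that begins with an edge of $R_h$, where $h\le i$, and ends in $M_s$. If $s(e_h)<s$, then it starts outside $M_s$. If $s(e_h)=s$, then its first edge is in $B_s$ or leaves $M_s$. In every case it meets $B_s$. So the edges of Type 3 form a $5$-head-light set.

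Every source satisfies $p(u)\ge s\ge1$, so the remaining edges have positive height. Thus $x\in P_s$. Put $q=p(x)$. Then $q\ge s$, and every source $u$ satisfies $p(u)\le q$.

\medskip\noindent\emph{Type 4: every sink $v$ satisfies $p(v)>q$.}
Here the sources are exactly the vertices of $C_e$ on which $p\le q$. For each $a\in A_s$, take the smallest class that contains $a$ and meets $Z_s$, if there is one, and fix a vertex $b_a$ of $Z_s$ in it. Let $A'_s\subseteq P_s$ consist of $A_s$ and the vertices $b_a$. Then $|A'_s|\le8$. We claim that $A'_s$ contains a source of $e$.

Take a sink $v$ and a source $u$. The cluster $M_{p(v)}$ is a later out-cluster, and it contains $v$ but not $u$. So its root $a$ belongs to $C_e\subseteq P_s$, and $a\in A_s$. If $p(u)=s$, then $C_e$ contains $a$ and meets $Z_s$. Thus $b_a\in C_e$, and $b_a$ is a source. If $p(u)>s$, then the out-cluster $M_{p(u)}$ meets $C_e$. It cannot contain $C_e$, by the reversed form of Lemma~\ref{lem:clusters}, because $M_{p(v)}$ splits $C_e$. So its root $a'$ belongs to $C_e\cap A_s$. This root lies in no other out-cluster. Hence $p(a')=p(u)$, and $a'$ is a source.

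List each $A'_s$ in a fixed order, and divide the edges into eight groups by the position of their source in the list. Order each group by nondecreasing $s(e)$. For $h\le i$, either $u_h=u_i$, or $s(e_h)<s(e_i)$ and $u_h\notin M_{s(e_i)}$. In both cases $u_h\notin Y_{e_i}$. By Corollary~\ref{cor:light}, the edges of Type 4 form an $8$-head-light set.

\medskip\noindent\emph{Type 5: some sink $v$ satisfies $p(v)\le q$.}
Assign $e$ to its tail $x\in Z_q$, and note that $e$ leaves $Z_q$. We claim that $B_q$ meets every walk that begins with an edge leaving $Z_q$ and ends at $v$. If $p(v)=q$, this follows from Lemma~\ref{lem:guard}. Otherwise $s\le p(v)<q$. Since $x\in P_s$, the cluster $M_q$ is then an out-cluster. It contains $Z_q$ but not $v$, so the walk meets its boundary. By the reversed form of Corollary~\ref{cor:light}, the edges of Type 5 with tail in any one part form a $5$-tail-light set.

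\medskip
The inward edges assigned to heads form a head-light set with constant $4+20+5+8=37$. By reversal, the outward edges assigned to heads in any one part form a $5$-head-light set. This gives the constant $42$ for heads, and the same holds for tails.
\end{proof}

\section{Strong Connectivity Preserver}\label{sec:preserver}

We now apply Theorem~\ref{thm:decomp} recursively. The graph $G$ and its critical edges stay fixed, and only the distribution $\omega$ changes. The first lemma shows how a child inherits a guard from its parent.

\begin{lemma}\label{lem:inherit}
Let $(T,A)$ be a guard of $U$, and let $(T',A')$ be a guard of $Z$. Let $T_Z$ be the set of edges of $T$ with head in $Z$. Then $(T'\cup T_Z,\;A'\cup(A\cap Z))$ is a guard of $U\cap Z$.
\end{lemma}

\begin{proof}
Take a walk with both ends in $U\cap Z$ in the graph defined by the new pair. It is a walk of $\Gg{T',A'}$, so it stays in $Z$, and therefore it uses no edge of $T$. Each of its class arcs comes from a class $C$ that meets $Z$ and avoids $A'\cup(A\cap Z)$. The class arcs of $C$ run in both directions in $\Gg{T',A'}$, so $C\subseteq Z$. Hence $C$ avoids $A$. The walk is thus a walk of $\Gg{T,A}$, and it stays in $U$.
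\end{proof}

The second lemma separates the two kinds of edges from the overview.

\begin{lemma}\label{lem:exposed}
Suppose that $U$ has a guard of size at most $30k$. Then there are a set $D(U)\subseteq V$ with $|\delta^+(D(U))|\le30k$ and a $90$-head-light set $F(U)$ with the following property. Every critical edge that enters $U$ and is not in $F(U)$ enters $D(U)$ and has a sink outside $D(U)$.
\end{lemma}

\begin{proof}
Let $(T,A)$ be the guard, and let $D=D(U)$ be the set of vertices reachable from $U$ in $\Gg{T,A}$. Then $\delta^+(D)\subseteq T$, and every class split by $D$ meets $A$. By the definition of a guard, an edge outside $T$ that enters $U$ has its tail outside $D$. Let $F(U)$ consist of the critical edges entering $U$ that belong to $T$ or have all their sinks in $D$. It remains to show that $F(U)$ is light, for which we use Corollary~\ref{cor:light} three times.

The edges in $T$ form a $30$-head-light set. The other edges have their tails outside $D$. Those with a source in $D$ form a $30$-head-light set, since a walk from $D$ to their tails meets $T$. For each remaining edge $e$, the sources are exactly the vertices of $C_e\setminus D$. So $D$ splits $C_e$, and $C_e$ contains some $a\in A$. For each such $a$, fix a vertex outside $D$ in the smallest class that contains $a$ and is split by $D$. This vertex is a source of every remaining edge whose class contains $a$. As $|A|\le30$, the remaining edges form a $30$-head-light set.
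\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
We build a rooted tree. Each node is a vertex set $U$ with a guard, and we write $n(U)=|U\cap W|$. The root is $V$, with the empty guard. A node with $n(U)\le k/r$ is a leaf. At every other node, with guard $(T,A)$, we apply Theorem~\ref{thm:decomp} with the following distribution.
\begin{itemize}
\item At even depth, $\omega$ is uniform on $U\cap W$.
\item At odd depth, we put weight $1$ on the head of each edge of $T$ and weight $k$ on each vertex of $A$, and normalize. If the guard is empty, we use any distribution.
\end{itemize}
The children of $U$ are those sets $U\cap Z$, for the parts $Z$, that meet $W$. Their guards are given by Lemma~\ref{lem:inherit}.

If the guard of $U$ has size $g$, then the guard of a child has size at most $g+5k$ when $U$ has even depth, and at most $2g/3+5k$ when $U$ has odd depth. By induction, guards have size at most $25k$ at even depth and at most $30k$ at odd depth. So Lemma~\ref{lem:exposed} applies to every node.

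Along any downward path, $n(U)$ shrinks by a factor of at least $3/2$ every two steps. Call a node \emph{large} if $n(U)>k$. The number of large nodes is
\[
\sum_{w\in W}\ \sum_{\text{large }U\ni w}\frac1{n(U)}\ \le\ |W|\cdot\frac2k\sum_{i\ge0}\Big(\frac23\Big)^i=\frac{6|W|}{k}.
\]
Each vertex lies in $O(\log(2r))$ nodes that are not large, because the recursion stops when $n(U)\le k/r$.

Now consider the critical edges with both ends in $W$. A leaf $U$ contains both ends of at most $r\cdot n(U)^2\le k\cdot n(U)$ of them. The leaves are disjoint, so this accounts for at most $k|W|$ edges. For any other edge, the lowest node that contains both ends is an internal node, and the decomposition at that node assigns the edge to one of its ends. By reversal, it suffices to count the edges assigned to heads.

For a node $U$ other than the root, let $F^*(U)$ consist of $F(U)$ and the edges assigned to a head in $U$ by the decomposition at its parent. This set is $132$-head-light.

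Let $e=(x,w)$ be assigned to $w$ at the lowest node $U_0$ containing both ends. Let $U_1,\dots,U_t$ be the nodes below $U_0$ that contain $w$, from top to bottom. Then $t\ge1$, the edge $e$ enters each of these nodes, and $e\in F^*(U_1)$. Let $i$ be the largest index with $e\in F^*(U_i)$. There are two cases.
\begin{itemize}
\item If $i<t$ and $U_{i+1}$ is large, we charge $e$ to $U_{i+1}$. By Lemma~\ref{lem:exposed}, $e$ enters $D(U_{i+1})$ and has a sink outside it. By (L2) for $F^*(U_i)$, the node $U_{i+1}$ receives $O(k^2)$ charges. Over all large nodes, this is $O(k|W|)$.
\item Otherwise we charge $e$ to the pair $(w,U_i)$. By (L1), each pair receives $O(k)$ charges. Here $U_i$ is the lowest node containing $w$, or it is the parent of a node that contains $w$ and is not large. So each $w$ occurs in $O(\log(2r))$ pairs.
\end{itemize}
The total is $O(k|W|\log(2r))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
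Start from $H=G$. As long as some edge is not $k$-critical in $H$, delete it. Each test takes polynomially many maximum flow computations. The final graph $H$ is a $k$-connectivity preserver of $G$, and all of its edges are $k$-critical in $H$. Apply Theorem~\ref{thm:critical} to $H$ with $W=V$. If $G$ is simple, we can take $r=1$. In general we can take $r=k$, because every edge parallel to a critical edge $e$ enters $Y_e$.
\end{proof}

Finally, we turn to vertex connectivity. Let $\kappa^\circ_G(u,v)$ be the largest $j$ such that $G$ has $j$ internally vertex-disjoint paths from $u$ to $v$, and also $j$ such paths from $v$ to $u$. The reduction below samples terminals in the manner of Chuzhoy and Khanna~\cite{CK12}.

\begin{theorem}\label{thm:vertex}
Every simple directed graph $G$ on $n$ vertices has a spanning subgraph $H$ with $O(k^3n)$ edges such that $\min\{\kappa^\circ_H(u,v),k\}=\min\{\kappa^\circ_G(u,v),k\}$ for all $u\ne v$.
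\end{theorem}

\begin{proof}
Let $H$ be a minimal subgraph with this property, and let $e\in E(H)$. By minimality and Menger's theorem, there are $u,v$ with $j=\kappa^\circ_H(u,v)\le k$, and a set $Q$ of $j-1$ edges and vertices, not including $u$ or $v$, that meets every walk from $u$ to $v$ in $H-e$.

Mark each vertex independently with probability $1/(2k)$. Build a graph $H'$ by replacing each vertex $y$ with two vertices $y^-,y^+$, and each edge $(y,z)$ with $(y^+,z^-)$. Add $k+1$ parallel edges $(y^-,y^+)$ if $y$ is marked, and one such edge otherwise. An edge in a bundle of $k+1$ parallel edges is never critical. So Theorem~\ref{thm:critical} applies with $r=1$, and $H'$ has $O(kn)$ critical edges.

With probability at least $1/(8k^2)$, both $u$ and $v$ are marked and no vertex of $Q$ is. In that event $\kappa_{H'}(u^+,v^+)\ge j$, while $Q$ gives $j-1$ edges that meet every walk from $u^+$ to $v^+$ in $H'-e$. So $e$ is critical in $H'$. Taking expectations gives $|E(H)|/(8k^2)=O(kn)$.
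\end{proof}

\paragraph{Open Questions.}
We do not know whether the factor $\log(2k)$ for multigraphs is necessary, or whether $O(kn)$ edges suffice for vertex connectivity. The undirected certificates of~\cite{NI92} can be computed in linear time, and it remains open to find directed preservers of optimal size in almost-linear time.

\paragraph{AI Disclosure.}
This paper, including its proofs, was produced by an AI model and has not been independently checked.

\end{document}
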